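\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb F}
\newcommand{\del}{\backslash}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\GF}{GF}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}[theorem]

\begin{document}
\title{Relaxations, inequivalent representations,\\ and a proof of Rota's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a finite field $\F$. We show that two $\F$-representable matroids whose rank functions differ on exactly one set have bounded path width. We also show that a $3$-connected matroid without long chains of low-order separations has a bounded number of inequivalent $\F$-representations.

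From these two theorems we deduce Rota's Conjecture: the class of $\F$-representable matroids has finitely many excluded minors. The proof uses neither the matroid minors structure theory announced by Geelen, Gerards, and Whittle nor the graph minors structure theorem.
\end{abstract}

\section{Introduction}

In 1970 Rota predicted that representability over a finite field is always decided by a finite list of obstructions.

\begin{conjecture}[Rota \cite{Rota}]\label{con:rota}
For every finite field $\F$ there are, up to isomorphism, finitely many excluded minors for the class of $\F$-representable matroids.
\end{conjecture}

Proofs have been published for $|\F|\le4$ \cite{Tutte,Bixby,Seymour,GGK}. In 2013 Geelen, Gerards, and Whittle announced a proof for all finite fields, which they outline in \cite{GGWrota}. It depends on their structure theory for minor-closed classes, and as far as we know it has not appeared. We use two published restrictions on excluded minors. The \emph{order} of a set $X$ in a matroid $M$ is $\lambda_M(X)=r(X)+r(E(M)-X)-r(M)$, and a \emph{chain} is a family of sets totally ordered by inclusion.

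\begin{theorem}[Geelen and Whittle \cite{GWbw}]\label{thm:bw}
For each finite field $\F$ and each $k$, finitely many excluded minors for $\F$-representability have branch width at most $k$.
\end{theorem}

\begin{theorem}[Ben-David and Geelen \cite{BG}]\label{thm:nested}
For each finite field $\F$ and each $k$, there is a bound on the length of a chain of sets of order at most $k$ in an excluded minor for $\F$-representability.
\end{theorem}

The work of Mayhew, Whittle, and Van Zwam \cite{MWZ} brings out two obstacles to bounding the branch width of an excluded minor. One is fragility: a large matroid might have no element that can be both deleted and contracted while keeping a given minor. They reduce the case $\F=\GF(5)$ to the Bounded Canopy Conjecture, which says that representable matroids of this kind have bounded branch width. The other obstacle is that, over every larger field, $3$-connected matroids can have arbitrarily many inequivalent representations \cite{OVW}. We deal with both.

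\begin{theorem}\label{thm:main}
Conjecture \ref{con:rota} holds for every finite field.
\end{theorem}

The first ingredient concerns \emph{path width}, the least $k$ for which the ground set has an ordering whose initial segments all have order at most $k$.

\begin{theorem}\label{thm:relax}
For each finite field $\F$ there is a $k$ such that, if the rank functions of two $\F$-representable matroids on the same ground set differ on exactly one set, then both matroids have path width at most $k$.
\end{theorem}

For branch width this is the conjecture on circuit-hyperplane relaxations studied by Geelen and Hoersch \cite{GH}. The case $\F=\GF(4)$ is due to Clark, Oxley, and Van Zwam \cite{COZ}. The second ingredient is the following.

\begin{theorem}\label{thm:count}
For each finite field $\F$ and each function $g:\mathbb N\to\mathbb N$ there is a $c$ with the following property. If $M$ is $3$-connected and, for each $k\le c$, has no chain of $g(k)$ sets of order at most $k$, then $M$ has at most $c$ inequivalent $\F$-representations.
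\end{theorem}

For prime fields this follows from the theorem of Geelen and Whittle on $k$-coherent matroids \cite{GWprime}. Hence Sections \ref{sec:loose} and \ref{sec:count} are needed only for the other fields. The idea of comparing an excluded minor with a nearly equal representable matroid comes from \cite{GGK,MWZ,GGWrota}. Our arguments use compactness and give no explicit bounds.

Section \ref{sec:prelim} collects the known results that we need. In Section \ref{sec:rigid} we translate Theorem \ref{thm:relax} into a statement about equations with a unique solution, and in Section \ref{sec:reroute} we prove that statement. Sections \ref{sec:loose} and \ref{sec:count} contain the proof of Theorem \ref{thm:count}. We prove Theorem \ref{thm:main} in Section \ref{sec:proof}, and record two applications in Section \ref{sec:app}.

We use the terminology of Oxley \cite{Oxley}. Throughout, $\F$ is a fixed field with $q$ elements, all representations are over $\F$, and constants may depend on $q$.

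\section{Preliminaries}\label{sec:prelim}

\subsection{Representations}

Representations are \emph{equivalent} if they differ by row operations and column scaling. A minor always comes with a specified choice of deleted and contracted elements, so a representation of a matroid induces one of each minor. To \emph{remove} an element is to delete or contract it. For a basis $B$ of $M$, the minor $M_B[S]$ is obtained by contracting $B-S$ and deleting the other elements outside $S$.

A connected matroid has a canonical decomposition by $2$-sums into \emph{parts}, each $3$-connected, a circuit, or a cocircuit. Up to equivalence, a representation is an independent choice of representations of the parts. By a \emph{cross ratio} we mean a $U_{2,4}$-minor. Its \emph{value} in a representation is the induced equivalence class. Two representations are equivalent if and only if they give each cross ratio the same value \cite{Wenzel}.

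\subsection{Connectivity}

The function $\lambda$ is symmetric, submodular, and does not increase in minors. If $[I\ A]$ represents $M$ with respect to a basis $B$, then
\begin{equation}\label{eq:cutrank}
\lambda(X)=\rk A[B\cap X,\,E-B-X]+\rk A[B-X,\,X-B].
\end{equation}
A minor $N$ \emph{retains the order} of $X\subseteq E(N)$ if $\lambda_N(X)=\lambda_M(X)$. In that case $M$ and $N$ have the same restriction to $X$ and the same contraction onto $X$, in every representation, so all subsets of $X$ keep their orders. Submodularity gives
\begin{gather}
\lambda(Q\cap Y)+\lambda(Q-Y)\le\lambda(Q)+2\lambda(Y),\label{eq:split}\\
\lambda_{M\del J}(Y)+\lambda_{M/J}(Y')\ge\lambda_M(Y\cap Y')+\lambda_M(Y\cup Y'\cup J)-|J|.\label{eq:BC}
\end{gather}

For $X\subseteq E-Q$, let $\kappa(X,Q)$ be the least order of a set between $X$ and $E-Q$. This is the rank function of a matroid on $E-Q$. By Tutte's Linking Theorem \cite{Oxley}, some minor on $X\cup Q$ gives $X$ order $\kappa(X,Q)$. Elements spanned by $Q$ can always be deleted along the way, so the restriction to $Q$ need not change. In particular, if $\kappa(I,Q)=|I|$, then $M/Q$ has a basis $C$, disjoint from $I$, with $C\cup I$ independent. We also use Bixby's Lemma \cite{Oxley}: if $M$ is $3$-connected, then $M\del e$ is $3$-connected up to series pairs or $M/e$ is $3$-connected up to parallel pairs.

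A \emph{tangle} of order $\theta$ selects a \emph{small} side of each partition of order less than $\theta$, so that singletons are small and no three small sets cover $E$. If $X$ has a small superset, its \emph{tangle rank} is the least order of one. When this is less than $\theta-1$, there is a unique maximal small superset of that order, the \emph{tangle closure} of $X$. A set is \emph{closed} if it equals its tangle closure, and \emph{independent in the tangle} if its tangle rank equals its size. Matroids of large branch width have tangles of large order.

\begin{theorem}[Geelen, Gerards, and Whittle \cite{GGWgrid}]\label{thm:grid}
For each $n$ there is a $\theta$ such that every tangle of order $\theta$ in a representable matroid dominates a minor isomorphic to the cycle matroid of the $n\times n$ grid.
\end{theorem}

Here \emph{dominates} means that the natural tangle of the grid induces a truncation of the given tangle. Thus, if $n$ is large compared with $k$, a set of order $k$ is small exactly when it contains fewer than half of the edges of the grid.

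\subsection{Ramsey-type results and ultraproducts}

Besides Ramsey's Theorem we need Higman's Lemma \cite{Higman}: in any infinite sequence of words over a finite alphabet, some word is a subsequence of a later one. We also need the next two results. A \emph{$d$-interval} is a union of intervals, one from each of $d$ fixed disjoint linear orders.

\begin{theorem}[Gy\'arf\'as and Lehel \cite{GL}]\label{thm:GL}
For all $d,n$ there is an $h$ such that every finite family of $d$-intervals either has $n$ pairwise disjoint members or is met by a set of at most $h$ points.
\end{theorem}

\begin{theorem}[Atminas \cite{Atminas}]\label{thm:atminas}
For each $n$ there is an $h$ with the following property. If neither a bipartite graph nor its bipartite complement has an induced matching of size $n$, then each side can be partitioned into at most $h$ classes so that no two classes induce a graph with an induced matching of size two.
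\end{theorem}

We often replace a sequence of finite counterexamples by a nonprincipal ultraproduct. An \emph{internal} object is an ultraproduct of finite ones, and theorems about finite objects transfer to internal ones. The word \emph{finite} keeps its usual meaning. A nonempty internal subset of an internal linear order has a least and a greatest element. In particular, an internal set of finite numbers has a finite bound. Within an ultraproduct, matroids, representations, and sets of elements are understood to be internal.

An \emph{infinite grid} is an ultraproduct of larger and larger square grids. In an infinite grid, every partition of finite order has exactly one finite side. Moreover, the order of a finite edge set is additive over pieces at infinite distance from each other. This gives the following fact.
\begin{itemize}
\item[(G)] A finite edge set with $t$ edges at pairwise infinite distance has order at least $t$. This remains true if finitely many edges are removed from the grid, provided the graph stays $2$-connected.
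\end{itemize}

\section{Rigid systems}\label{sec:rigid}

\begin{definition}
A \emph{system} consists of disjoint finite sets $X,Y$, two $X\times Y$ matrices $A,A'$ over $\F$ whose corresponding submatrices have equal rank, and vectors $\alpha,\gamma\in\F^X$ and $\beta,\rho\in\F^Y$, with $\alpha$ and $\beta$ nowhere zero. A \emph{solution} is a pair $(u,v)\in\F^X\times\F^Y$ such that $\gamma\cdot u=\rho\cdot v=0$ and
\[
u_x(\alpha+Av)_x=0\quad(x\in X),\qquad v_y(\beta+uA')_y=0\quad(y\in Y).
\]
The system is \emph{rigid} if $(0,0)$ is its only solution.
\end{definition}

The \emph{labels} of $x$ and $y$ are $(\alpha_x,\gamma_x)$ and $(\beta_y,\rho_y)$. The \emph{entry} at $(x,y)$ is the pair $\mathbf A_{xy}=(A_{xy},A'_{xy})$, and boldface will always denote such a pair of matrices. Rigidity is preserved by passing to subsets of $X$ and $Y$, and by transposition (which interchanges the roles of $A$ and $A'$). It is also preserved by scaling rows and columns of $A$ or $A'$ together with the labels.

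\begin{theorem}\label{thm:rigid}
The path width of $M[I\ A]$ is bounded over all rigid systems.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:relax}, assuming Theorem \ref{thm:rigid}]
Suppose the rank functions of $M_1,M_2$ differ only on $H$, with $r_1(H)<r_2(H)$. Comparing $H$ with the sets $H-x$ and $H+y$ shows that $H$ is a basis of $M_2$ and a closed circuit of $M_1$. The case $H=E$ is trivial. Otherwise choose $e\in H$ and $f\notin H$, and let $[I\ A_i]$ represent $M_i$ with respect to the basis $H-e+f$. Put $X=H-e$ and $Y=E-H-f$. Let $A,\alpha,\rho$ be $A_1[X,Y]$, $A_1[X,e]$, $A_1[f,Y]$, and let $A',\gamma,\beta$ be the corresponding pieces of $A_2$. This is a system, and $A_1[f,e]=0\ne A_2[f,e]$.

Given a solution, let $C$ be the union of the supports of $v$ and $\alpha+Av$. Then $C$ spans $e$ in $M_1$. In $M_2$, the linear functional with value $1$ at $f$ and $u_x$ at each $x\in X$ vanishes on $C$ but not at $e$. So $C+e=H$, which gives $v=0$ and then $u=0$. Hence the system is rigid, and the result follows.
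\end{proof}

\subsection{Homogeneous sequences}

Let $Z_1,\dots,Z_m$ be disjoint tuples in $X\cup Y$, indexed by a common set of row letters and column letters. The sequence is \emph{homogeneous} if labels depend only on letters, and there are $\mathbf U,\mathbf D,\mathbf L$ such that the submatrix with rows in $Z_i$ and columns in $Z_j$ is $\mathbf U$, $\mathbf D$, or $\mathbf L$ according as $i<j$, $i=j$, or $i>j$. Its \emph{conflict digraph} has the letters as vertices. For a row letter $x$ and a column letter $y$, there is an arc $x\to y$ if $\mathbf D_{xy}\ne\mathbf L_{xy}$, and an arc $y\to x$ if $\mathbf D_{xy}\ne\mathbf U_{xy}$.

\begin{lemma}\label{lem:acyclic}
In a rigid system, a homogeneous sequence that is sufficiently long in terms of its number of letters has an acyclic conflict digraph.
\end{lemma}

\begin{proof}
The matrix $\left(\begin{smallmatrix}D&L\\L&L\end{smallmatrix}\right)$ is a submatrix of $A$ of rank $\rk L+\rk(D-L)$. Applying this to single letters shows that $D-L$ and $D'-L'$ have the same support. So do $D-U$ and $D'-U'$. Suppose there is a directed cycle, and keep only the $2k$ letters of a shortest one. All four matrices now have one nonzero entry in each row and column.

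Keep $m=(q^k)!$ tuples. Define $s_0=0$ and
\[
(D-U)s_i=(D-L)s_{i-1}-\alpha .
\]
This iterates a permutation of $\F^k$, so $s_m=0$. Let $v$ equal $s_i-s_{i-1}$ on the columns of $Z_i$. Then $\alpha+Av$ vanishes on all rows of the sequence, so $v\ne0$, and $\rho\cdot v=0$ because $s_m=0$. The transposed construction gives $u$, and $(u,v)$ is a solution.
\end{proof}

A \emph{staircase} in a product of two linear orders is a set that becomes a down-set after possibly reversing either order. The next lemma is an analogue of the monotone gridding theorem of Huczynska and Vatter \cite{HV}.

\begin{lemma}\label{lem:stairs}
The rows and columns of a rigid system can be partitioned into boundedly many linearly ordered \emph{classes}, each with constant label, so that in the block formed by a row class and a column class each value occupies a staircase.
\end{lemma}

\begin{proof}
Consider the bipartite graph formed by the entries with a given value. A large induced matching in it or its complement yields a long homogeneous sequence with two letters and $\mathbf D\notin\{\mathbf U,\mathbf L\}$, contrary to Lemma \ref{lem:acyclic}. Apply Theorem \ref{thm:atminas} to every value, and take a common refinement that also separates the labels. For each block and each value there is now a linear order on the rows and columns of the block, such that $\mathbf A_{xy}$ has that value exactly when $x$ precedes $y$.

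Fix a row class, and the $d$ orders in which it takes part. Write $x\prec x'$ in one of these orders if $x<y<x'$ for some column $y$. Call a subset of the class \emph{monotone} if, after reversing some of the orders, it has no pair with $x\prec x'$ in one order and $x'\prec x$ in another. Each subset has a $d$-interval as its convex hull.

Suppose that many non-monotone subsets have disjoint hulls. By Ramsey's Theorem, and after reversals, many of them appear in the same succession in all $d$ orders. Each supplies a tuple with $x<y_1<x'$ in one order and $x'<y_2<x$ in another. A homogeneous subsequence of these tuples has the closed walk $x\to y_1\to x'\to y_2\to x$, a contradiction. So, by Theorem \ref{thm:GL}, boundedly many points meet the hulls of all non-monotone subsets. Cutting the orders at these points divides the class into boundedly many monotone sets. Each of these has a linear order along which all $d$ neighbourhoods vary monotonically. Treat every row class and column class in this way.
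\end{proof}

\subsection{Points and charts}

Until the end of Section \ref{sec:reroute} we assume that Theorem \ref{thm:rigid} is false, and work in an ultraproduct of rigid systems whose path widths tend to infinity. It has finitely many classes, and its finite subsystems are rigid.

A \emph{gap} of an internal linear order is a partition into a nonempty lower part with no maximum and an upper part with no minimum. Neither part is internal. A \emph{point} is an element or a gap of a class. The points are the ultrafilters of the Boolean algebra generated by the intervals $[a,b]$, so they form a compact space in which these intervals are clopen. A row point $p$ and a column point $p'$ are \emph{adjacent} if $\mathbf A$ is nonconstant on $I\times J$ for all intervals $I$ around $p$ and $J$ around $p'$. Adjacency is a closed relation, and we regard the points as the vertices of a bipartite graph.

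\begin{lemma}\label{lem:adjacent}
Each point has boundedly many neighbours. If $p$ and $p'$ are adjacent, then they are gaps, and $\mathbf A$ takes exactly two values on a small box $I\times J$ around them. There is an internal shuffle of $I$ with $J$ or its reverse, in which $p$ and $p'$ define the same gap, such that $\mathbf A_{xy}$ records which of $x,y$ comes first.
\end{lemma}

\begin{proof}
Some staircase $S$, say a down-set, is neither empty nor full on any box around $(p,p')$. A single row or column of $S$ is clopen, so $p$ and $p'$ are gaps. Also $S$ contains the quadrant $x<p$, $y<p'$ and misses the opposite quadrant. Since gaps are not internal, the row of $S$ at any $x<p$ extends beyond $p'$, and likewise for columns. Hence another staircase that is nonconstant near $(p,p')$ must be an up-set containing the opposite quadrant, and there is only one such. This gives the two values and the shuffle. Finally, $S$ and $p$ determine $p'$, since the column of $S$ at an element between two candidates would define $p$ internally.
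\end{proof}

Near any finite set of points the matrix resembles a letter graph in the sense of Petkov\v sek \cite{Pet}.

\begin{lemma}\label{lem:chart}
Let $\Gamma$ be a finite connected set of points. There are disjoint intervals $I_p$ around the points $p\in\Gamma$, an internal linear order $<$ on their union that is monotone on each $I_p$, and matrices $\mathbf U,\mathbf L$ indexed by $\Gamma$ that differ exactly at adjacent pairs, such that for $x\in I_p$ and $y\in I_{p'}$,
\[
\mathbf A_{xy}=\mathbf U_{pp'}\ \text{ if }x<y,\qquad \mathbf A_{xy}=\mathbf L_{pp'}\ \text{ if }y<x.
\]
\end{lemma}

\begin{proof}
Take the intervals small enough for nonadjacent pairs to give constant blocks and for Lemma \ref{lem:adjacent} to apply. Each shuffle gives an internal monotone map from a neighbourhood of $p$ to one of $p'$, taking the two sides of $p$ to the two sides of $p'$. If the composite $h$ around a cycle of $\Gamma$ interchanged the sides of $p$, then $\{x:x<h(x)\}$ would define $p$ internally. So we can orient the intervals so that all shuffles respect the orientations.

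For adjacent $p,p'$, direct each pair in $I_p\times I_{p'}$ according to the shuffle. It suffices to make this digraph acyclic. Adding the orders of the $I_p$ then creates no cycle, and we take an internal linear extension. A shortest directed cycle visits each $I_p$ at most once, since an earlier element of $I_p$ has all the out-neighbours of a later one. So it follows a cycle of $\Gamma$.

Fix a directed cycle of $\Gamma$. To each directed cycle that follows it, assign the $d$-interval spanned by its arcs in their shuffles. Cycles with disjoint $d$-intervals appear in the same succession in all these shuffles, so many of them would contradict Lemma \ref{lem:acyclic}. By Theorem \ref{thm:GL}, finitely many elements meet all the $d$-intervals. Shrink the $I_p$ until their hulls in the shuffles avoid these elements.
\end{proof}

We call this structure a \emph{chart}, and call $p$ the \emph{letter} of the elements and points of $I_p$. Each point of the chart determines an element or a gap of $<$, its \emph{position}. Two such points are adjacent if and only if they have adjacent letters and the same position. In particular the points of $\Gamma$ have a common position. If $|\Gamma|>1$, then every finite word over $\Gamma$ is spelled by an increasing sequence of elements arbitrarily near that position.

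By compactness, every sufficiently small interval $T$ of $<$ around the common position has the following property. If all neighbours of $p$ lie in $\Gamma$, then any two elements of $T$ with letter $p$ have the same entries towards all elements outside the chart. We call such a $T$ a \emph{window}.

A \emph{track} is a two-way infinite induced path of points.

\begin{lemma}\label{lem:omega}
There is a nonempty compact shift-invariant set $\Omega$ of tracks in which every forward orbit is dense.
\end{lemma}

\begin{proof}
Suppose that all components are finite, and choose a chart and a window for each component $\Gamma$. Every subinterval of the window has order at most $|\Gamma|$, by \eqref{eq:cutrank}, because its elements with a given letter have the same entries towards its complement. Finitely many windows cover all points. List them one after another, omitting repeated elements. Each initial segment of this list is a union of boundedly many such subintervals. So the path width is finite, a contradiction.

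Hence there are arbitrarily long induced paths. Any two-way infinite limit $\omega$ of induced paths is a track. Indeed, it is a walk. In a chart for a finite piece of it, the corresponding points of a close approximation all have the same position, so they inherit every coincidence and adjacency of that piece. Thus the tracks form a nonempty compact set. Let $\Omega$ be a minimal nonempty closed shift-invariant subset.
\end{proof}

\section{Rerouting along a track}\label{sec:reroute}

We now use a track to construct a nonzero solution. The elements near a track behave like a planar grid, through which we route coloured currents. If suitable further points are attached to the track, then currents can cross, and a polynomial argument supplies the solution. Otherwise the boundary of the grid is glued to itself in a bounded pattern, as in a surface, and Higman's Lemma applies. This division resembles the one between clique minors and surfaces in the theory of unique linkages \cite{RS}.

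\subsection{Currents and colours}

The matrices $\mathbf U,\mathbf L$ do not depend on the chart, except that reversing $<$ interchanges them. So we may regard them as defined on a whole component. Put $K=L-U$ and $K'=L'-U'$. Corresponding finite submatrices of $K$ and $K'$ have equal rank, because $\left(\begin{smallmatrix}U&U\\L&U\end{smallmatrix}\right)$ occurs in $A$ and has rank $\rk U+\rk K$.

A \emph{state} on a finite set of points is a vector $z$ on its rows together with a vector $w$ on its columns. A \emph{move} of amount $t\in\F$ at a row $p$ is allowed if $z_p=0$, and subtracts $t$ times row $p$ of $K'$ from $w$. A move at a column $p$ is allowed if $w_p=0$, and adds $t$ times column $p$ of $K$ to $z$. Moves are reversible.

Let $P=x_1y_1x_2\cdots y_{\ell-1}x_\ell$ be a segment of a track, beginning and ending with rows. After scaling, $K$ and $K'$ both restrict on $P$ to the matrix $\partial$ whose nonzero entries are $\partial_{x_iy_i}=1$ and $\partial_{x_{i+1}y_i}=-1$. On $P$ write $w=-\phi\partial$ with $\phi\in\F^\ell$. We call $(z,\phi)$ a \emph{configuration}, and say that \emph{strand} $i$ has \emph{current} $z_i$ and \emph{colour} $\phi_i$. The strand is \emph{empty} if $z_i=0$. A move at $x_i$ adds $t$ to the colour of an empty strand. A move at $y_i$ transfers current between two neighbouring strands of equal colour. A move at a row $h\notin P$ adds $t\delta$ to $\phi$, where $\delta$ is a fixed vector such that $\delta\partial$ is row $h$ of $K'$ on $P$.

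Let $\mathcal G$ be the free product of $q$ copies of $(\F,+)$, one for each colour. Write $[a]^s$ for the element $s$ of the copy with colour $a$, and call it a \emph{token}. The \emph{word} of a configuration is $[\phi_1]^{z_1}\cdots[\phi_\ell]^{z_\ell}\in\mathcal G$. Moves on $P$ let tokens slide through empty strands and merge. So two configurations with the same word are joined by moves on $P$. The same is true within any interval of strands.

Give each strand an \emph{in-port} and an \emph{out-port}, with signs $\sigma=-1$ and $\sigma=1$. Let $W_a$ be the row of $U$ on $P$ if $a$ is an in-port, and the row of $L$ if $a$ is an out-port. Define $W'$ similarly. These are corresponding $2\ell\times(\ell-1)$ submatrices of $A$ and $A'$, of rank $\ell-1$. An assignment of currents and colours to all ports consists of an in-configuration and an out-configuration. It is \emph{admissible} if, for some $v$,
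\begin{equation}\label{eq:adm}
z=\alpha+Wv,\qquad \rho\cdot v=0,\qquad \beta+\sum_a\sigma_a\phi_aW'_a=0,\qquad \sum_a\sigma_a\phi_a\gamma_a=0 .
\end{equation}
It is \emph{nontrivial} if $v\ne0$, which is the case whenever some port has current zero. There is a trivial admissible assignment in which both configurations are $(\alpha,\phi^0)$, where $\phi^0\partial=-\beta$.

\begin{lemma}\label{lem:nomoves}
Take a nontrivial admissible assignment and finitely many further points of the component. The in-configuration extends to a state from which no sequence of moves, with total amount zero at each further point, reaches the out-configuration. In particular the two words are different.
\end{lemma}

\begin{proof}
Let $u=\phi^{\rm out}-\phi^{\rm in}$, and extend $u$ and $v$ by zeros. Start from the state $(\alpha+Uv,\beta+uL')$, which agrees with the in-configuration by \eqref{eq:adm}. A sequence as described has total amounts $u$ and $v$. In a chart, choose an increasing sequence of elements whose letters are the points at which the moves are made, and give each element the amount of its move. At a chosen row, $\alpha+Av$ equals the value of $z$ at the time of that move, and similarly for columns. So we have a nonzero solution.
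\end{proof}

The next lemma uses the device behind the Chevalley--Warning Theorem. Put $d=(q-1)(q^2+2)$.

\begin{lemma}\label{lem:sparse}
If $\ell>d+1$, then there is a nontrivial admissible assignment whose two words agree in the abelianization of $\mathcal G$, and in which all but at most $d$ ports have current zero or colour zero. In particular both words have length at most $2d+1$.
\end{lemma}

\begin{proof}
Choose a set $J$ of ports indexing a row basis of $W$, and hence of $W'$. The currents on $J$ and the colours off $J$ are coordinates on the affine space given by the first and third equations of \eqref{eq:adm}. We require two more linear equations. For each colour $b$ we also require
\[
\sum_a\sigma_az_a\bigl(1-(\phi_a-b)^{q-1}\bigr)=0 .
\]
The indicator function of these requirements is a polynomial of degree at most $d$, and it is nonzero at the trivial assignment. Choose a monomial of its reduced form, and set all variables outside that monomial to zero. The result is still a nonzero function. So the requirements hold at a point with at most $d$ nonzero coordinates.
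\end{proof}

\subsection{The component of a track}

\begin{lemma}\label{lem:cross}
Let $\omega$ be a track with rows $x_i$, and let $g\notin\omega$ be a column with a neighbour on $\omega$. Put $c_i=K_{x_ig}$ and $c_i'=K'_{x_ig}$.
\begin{enumerate}
\item The neighbours of $g$ on $\omega$ are one row or two consecutive rows.
\item Let $h\notin\omega$ be a row of the same component. Suppose $\delta\partial$ is row $h$ of $K'$ on $\omega$, and $\delta$ vanishes far to the left or far to the right. Then $K'_{hg}=\sum_ic_i'\delta_i$.
\end{enumerate}
The transposed statements also hold.
\end{lemma}

\begin{proof}
Take a segment $P$ extending far beyond the neighbours of $g$ and $h$, and the assignment from Lemma \ref{lem:sparse}. We show that if either statement fails then, from any state, a short word $w_1[a]^s[b]^tw_2$ can be changed into $w_1[b]^t[a]^sw_2$ with total amount zero at $g$ and $h$. Such changes lead from the in-word to the out-word, contradicting Lemma \ref{lem:nomoves}.

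The quantity $\eta=w_g+\sum c_i'\phi_i$ is unchanged by moves on $P+g$. Let $x_i$ be the first neighbour of $g$, and let $j>i$ be least such that no neighbour comes after $x_j$. Put $[a]^s$ and $[b]^t$ on strands $i$ and $i+1$, with $w_1$ to their left and $w_2$ to the right of strand $j$. Suppose that now $w_g=0$. Move at $g$ by $\tau=-s/c_i$. This empties strand $i$, and the word becomes
\[
w_1\,[b]^t\prod_{i<k\le j}[\phi_k]^{\tau c_k}\;w_2 .
\]
By moves on $P$, put $w_1[b]^t$ to the left of strand $i$, leaving strands $i,\dots,j$ with their present colours and with currents $0,\tau c_{i+1},\dots,\tau c_j$. Then $w_g=0$ again, and a move at $g$ by $-\tau$ completes the interchange.

If (1) fails, then $j\ge i+2$, and we can arrange $w_g=0$ by choosing the colour of strand $j$. This proves (1).

Suppose (2) fails, say with $\delta$ vanishing on the left. Then a move at $h$ can give $\eta$ any value. Park $w_1[a]^s[b]^t$ far to the left and $w_2$ far to the right. Next make $z_h=0$. If $h$ has a neighbour on $P$, use a move there. Otherwise $\delta=0$ and $K_{hg}\ne0$, and we use a move at $g$. In either case we first recolour empty strands to allow the move. Now move at $h$ so that $\eta=c_i'a+c_{i+1}'b$, and carry out the interchange as above. Return to the configuration that followed the move at $h$, except that the two parked tokens are interchanged. The net amount since that move is zero at $g$ and at every neighbour of $h$ on $P$, so $z_h=0$ again. Undo the move at $h$ and the preparatory moves.
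\end{proof}

A row of the component is \emph{balanced} for $\omega$ if its row of $K$, restricted to $\omega$, is a multiple (possibly zero) of that of a row of $\omega$. By Lemma \ref{lem:cross}(1), this says that its entries on $\omega$ sum to zero. Balanced columns are defined similarly, and $K'$ gives the same notions. Call $\omega$ \emph{primal} if all rows are balanced, and \emph{dual} if all columns are. Two rows, or two columns, are \emph{twins} if they are proportional in $K$, and hence in $K'$.

\begin{lemma}\label{lem:strip}
Every track is primal or dual. If $\omega$ is primal, then every row of its component is a twin of a row of $\omega$, and every column is adjacent to one row or two consecutive rows of $\omega$.
\end{lemma}

\begin{proof}
For an unbalanced row $h$, the two choices of $\delta$ in Lemma \ref{lem:cross}(2) differ by a nonzero constant. So $\sum c_i'=0$ for every $g$, and $\omega$ is dual.

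Now let $\omega$ be primal, and let row $h$ of $K'$ restrict on $\omega$ to $t$ times row $x_i$. By Lemma \ref{lem:cross}(2), $K'_{hg}=tK'_{x_ig}$ for every column $g$ with a neighbour on $\omega$. If $t\ne0$, the transposed statement shows that $h$ is adjacent to no other column. So the twins of the $x_i$, together with their neighbours, form the whole component.
\end{proof}

In the component of a primal track, give the twin classes of rows consecutive even \emph{heights}, and give a column joining two classes the height between theirs. The other columns are \emph{pendant}. Every track of the component passes once through each height, in order, and so is primal. Components of dual tracks have the transposed description.

Given such a component and an integer $n$, let $\Delta$ consist of the points with height in $[-n-1,n+1]$ and their pendant neighbours. In a chart for $\Delta$, a \emph{pass} is a subpath of a track of $\Omega$ whose letters run through all these heights. Its points have a common position. Distinct passes of one track have distinct positions, since tracks are induced.

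If the window $T$ is small enough, then each visit to $T$ by a track of $\Omega$ is part of a pass. For otherwise, as $T$ shrinks, the offending tracks accumulate at a track of $\Omega$ through $\Delta$. That track makes a pass there, and so do all tracks near it. We call a chart with such a window a \emph{box of radius $n$}.

\begin{lemma}\label{lem:unmixed}
Either all tracks of $\Omega$ are primal, or all are dual.
\end{lemma}

\begin{proof}
Suppose $\omega\in\Omega$ has an unbalanced column $g$, and another track of $\Omega$ lies in a component $\Gamma$ that is not primal. Then $\Gamma$ is dual, so it does not contain $\omega$. It has a pendant row, or two rows of equal height that are not twins. Every track of $\Gamma$ has an unbalanced row among these one or two. Take a box for $\Gamma$ centred there, with radius $n$ large compared with $d$. Let $\pi_0$ be the common position of the points of $\Delta$.

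By Lemma \ref{lem:omega}, the forward half of $\omega$ has passes at positions approaching $\pi_0$, say from above. Start with a segment of $\omega$ extending far on both sides of $g$. Choose $b>\pi_0$ in the window so that neither $g$ nor a point of this segment has its position in $[\pi_0,b]$. Follow $\omega$ forward to its first pass at a position $\pi\in(\pi_0,b)$. Let $P_1$ be the longest part of this pass that has heights in $[-n,n]$ and begins and ends with rows. Let $P$ be our segment, extended so that it ends with $P_1$ on the right. No point of $P+g$ outside this pass has its position in $[\pi_0,\pi]$. Let $h\in\Delta$ be a central row that is unbalanced for the letters of $P_1$.

Orient a chart for $P+g$ to agree with the box along the pass. Elements of the box near $\pi_0$ with the letters of $P_1$ have the same labels, and the same entries towards elements near $P+g$, as early elements near $P_1$ would have. This follows from the choice of $\pi$ and the window property. Elements with letter $h$ can be placed among them. Hence the proof of Lemma \ref{lem:nomoves} applies to any sequence consisting of moves on $P_1+h$ followed by moves on $P+g$, where $h$ is adjacent only to columns of $P_1$. We construct such a sequence for the assignment of Lemma \ref{lem:sparse}.

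Since $g$ is unbalanced, there is a colour $a_0$ such that $w_g=0$ when the strands adjacent to $g$ have colour $a_0$. So moves on $P+g$ can insert or erase a token of colour $a_0$ anywhere in a short word, and the amount used at $g$ is proportional to the current of the token. Next consider $h$, keeping the strand between its neighbours (if there is one) empty. Since $h$ is unbalanced, there is a $\psi_0$ such that a move at $h$ is allowed exactly when the total current to its left is $\psi_0$. The move adds any chosen constant to all colours on its right. Two opposite moves can therefore shift all colours in one factor of the word, provided that the factor has total current zero and is preceded by total current $\psi_0$.

Let the two words be $w_{\rm in}$ and $w_{\rm out}$. Choose a token $\tau$ so that $w_{\rm in}\tau$ has total current $\psi_0$. Write
\[
\tau^{-1}w_{\rm in}^{-1}w_{\rm out}\,\tau=k_1\cdots k_r,
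\]
where each $k_i$ is a conjugate of a commutator of two tokens. There are finitely many possible left-hand sides, so all lengths are bounded in terms of $q$. Within $P_1$, slide the existing tokens to the left, and append the trivial word $\tau k_1k_1^{-1}\cdots k_rk_r^{-1}\tau^{-1}$. Use $h$ to shift the colours of each factor $k_i^{-1}$ so that one colour of its commutator becomes $a_0$. Then use $g$ to erase the two mutually inverse tokens of colour $a_0$ in each of these commutators. The shifted factors collapse, and the word becomes $w_{\rm out}$. The total amounts at $h$ and $g$ are zero, a contradiction.
\end{proof}

\subsection{Pairing the ports}

By transposing, we may assume that all tracks of $\Omega$ are primal. Fix $\omega\in\Omega$. A \emph{band} is a matching, preserving or reversing order, between two disjoint intervals, each consisting of in-ports or of out-ports.

\begin{lemma}\label{lem:bands}
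There is a $k$ such that the ports of every segment $P$ of $\omega$ can be partitioned into at most $k$ single ports and at most $k$ bands with the following property. For each matched pair $\{a,b\}$ there are nonzero $c,c'\in\F$ such that $W_a-cW_b$ and $W_a'-c'W_b'$ lie in a space $\mathcal D$, of dimension at most $k$, that depends only on $P$.
\end{lemma}

\begin{proof}
The rows on tracks of $\Omega$ form a compact set. So there are finitely many boxes of radius $2$ such that each of these rows lies in one of their windows with a letter of height $0$. All bounds below depend only on these boxes.

In each box, list by position the passes of $\omega$ that meet $P$. All but at most two lie within $P$. Take two consecutive passes that lie within $P$, and their rows at one of the heights $-2,0,2$, with letters $r$ and $r'$. One port $a$ of the first row is realized by an element just above its position, and one port $b$ of the second by an element just below its position. Join $a$ to $b$. No column of $P$ has its position between these two elements, and row $r$ of $K$ is $c$ times row $r'$ for some $c\ne0$. Hence $W_a-cW_b$ equals $U_{rs}-cU_{r's}$ at each column of $P$ with letter $s$. At columns outside the chart it is determined by $r$ and $r'$, by the window property. So, up to scaling, there are boundedly many such differences, and likewise for $W'$. Let $\mathcal D$ be their span.

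We have defined a graph on the $2\ell$ ports. All but boundedly many ports are joined at height $0$ in some box. Modulo $\mathcal D$, the rows of $W$ in one component of this graph are proportional. So there are at least $\ell-1-\dim\mathcal D$ components, and all but boundedly many ports lie in components of size two. If $a$ and $b$ are joined at height $0$, then the two ports next to $a$ are joined to the two ports next to $b$. So, apart from boundedly many ports, the graph is a union of boundedly many bands.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Take a segment with bands as in Lemma \ref{lem:bands}. In each band, name the pairs $(a,b)$ with all the $a$ in the same interval. Starting from the trivial assignment, choose $s,t\in\F$ for each pair and set
\[
z_a=\alpha_a+cs,\quad z_b=\alpha_b+s,\quad \phi_a=\phi^0_a+\sigma_at,\quad\phi_b=\phi^0_b-\sigma_bc't .
\]
Admissibility amounts to boundedly many homogeneous linear equations in these parameters. For the colours this is immediate from \eqref{eq:adm}. For the currents, each $v$ annihilated by $\mathcal D$, by $\rho$, and by the rows $W_a$ of the single ports gives an allowed choice of the $s$. These choices form a space of dimension at least $\ell-2k-2$, and there are at most $\ell$ pairs.

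To \emph{blank} a pair is to choose $s,t$ so that $z_a=0$ and $\phi_b=0$. The \emph{charge} of the pair lists the resulting $z_b$ and its resulting contributions to the linear equations. Charges lie in a fixed finite vector space. Label each pair by $(\alpha_a,\phi_a^0,\alpha_b,\phi_b^0)$, its charge, and the total charge of the earlier pairs of its band. Each band is now a word over a finite alphabet.

Consider segments of increasing lengths. Infinitely many have the same arrangement of single ports and bands, the same trivial values at the single ports, and the same total charge in each band. By Higman's Lemma there are two of them such that every band of the shorter is a subsequence of the corresponding band of the longer. In the longer segment, take $s=t=0$ on the embedded pairs and blank all other pairs.

By the choice of labels, each maximal run of blanked pairs has total charge zero. So the assignment is admissible, and it is nontrivial because some pair is blanked. Each run contributes the identity to the words: on one side its currents vanish, and on the other side its colours are zero and its currents sum to zero. Hence the in-word and the out-word are those of the trivial assignment of the shorter segment. They are therefore equal, contradicting Lemma \ref{lem:nomoves}.
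\end{proof}

\section{Loose elements}\label{sec:loose}

An element $e$ of $M$ is \emph{loose} if two inequivalent representations of $M$ are equivalent on $M\del e$. \emph{Coloose} elements are defined dually. Loose elements are not fixed in the sense of \cite{GWprime}. For a loose element we fix such a pair, and view it as one represented extension $M^e$ of $M$ by an alternative position $e'$ for $e$. The following property passes to minors.
\begin{itemize}
\item[(L)] A subset of $E(M)-e$ that spans $e$ spans the whole line $ee'$.
\end{itemize}
Different loose elements may come with different representations.

A \emph{platform} is a matroid $N$ with a partition $(P,Q)$ of its ground set, such that $N|Q$ is the cycle matroid of a square grid, and $P$ is skew to the rest of $Q$ once the top row of the grid is contracted.

\begin{lemma}\label{lem:platform}
There is a $c_0$ such that every platform in which $Q$ is spanning has at most $c_0$ inequivalent representations.
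\end{lemma}

\begin{proof}
Give the grid its standard representation. The elements of $P$ become vectors, defined up to scaling, whose coordinates are the edges of the top row. Contracting such an edge drops a coordinate. By taking a minor of the rest of the grid we can supply the indicator vectors of any laminar family of intervals of coordinates. In particular the matroid determines which coordinates of a vector are zero and which are equal. So each element has at most $q!$ possible positions.

Place the elements one at a time. If there are very many representations, then along some representation there are many steps with a choice. This gives a long sequence $v_1,v_2,\dots$, with alternatives $v_i'$ not parallel to $v_i$, that has the following property. After dropping any coordinates, if $v_i$ is spanned by earlier vectors $v_j$ and a laminar family of intervals, then so is $v_i'$. We pass to subsequences freely.

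Suppose first that one coordinate $g$ is nonzero in many $v_i$. Scale so that $v_i(g)=v_i'(g)=1$, and choose $a_i$ with $v_i(a_i)\ne v_i'(a_i)$. Restricting to $\{g,a\}$ shows that $v_j(a)=v_i(a)$ with $j<i$ implies $v_i'(a)=v_i(a)$. So we may assume that the $a_i$ are distinct and lie on one side of $g$. By Ramsey's Theorem we may assume that $v_j(a_i)$ is $l$, $\delta$, or $u$ according as $i<j$, $i=j$, or $i>j$. Then $\delta\ne u$. After passing to alternate indices, $v_j'(a_i)=l$ for $i<j$. Also $\delta\ne l$, since $v_j$ and $v_j'$ have the same equal coordinates. Define $\mu_0=0$ and
\[
\mu_i(\delta-l)+\mu_{i-1}(u-\delta)=1,
\]
and let $n\le q$ be the first positive index with $\mu_n=0$. On the coordinates $g,a_1,\dots,a_n$, the vector $\sum_{i<n}\mu_i(v_i-v_{i+1})$ is the indicator of the interval $\{a_1,\dots,a_n\}$. So this indicator and $v_1,\dots,v_{n-1}$ span $v_n$, and hence $v_n'$. These $n$ vectors then span the unit vector at $a_n$, and therefore all $n+1$ dimensions, a contradiction.

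Otherwise choose coordinates $a_i<b_i$ on which $v_i$ and $v_i'$ are independent, and drop all others. We may assume that $v_i$ and $v_i'$ are supported on $\{a_i,b_i\}$, that these pairs are disjoint, and that $v_i=(1,t)$ there for a fixed $t\ne0$. If two of the intervals $[a_i,b_i]$ overlap, say the first two, keep only their four coordinates. Then $v_1$ and the intervals $\{a_1,a_2\}$ and $\{b_1,b_2\}$ span $v_2$ but not $v_2'$. If none overlap, we may assume up to reflection that $a_1<b_1<\dots<a_n<b_n$ with $n=q-1$. Keep these coordinates. Since $t^n=1$, the vectors $v_1,\dots,v_{n-1}$, the intervals $\{b_i,a_{i+1}\}$, and the full interval span a hyperplane that contains $v_n$ but not $v_n'$. Both cases give a contradiction.
\end{proof}

\begin{theorem}\label{thm:loose}
There are $m$ and $\theta$ such that no $3$-connected matroid has a tangle of order $\theta$ in which $m$ loose elements are independent.
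\end{theorem}

\begin{proof}
Fix $m$ large compared with $c_0$, and suppose there are examples for every $\theta$. Their ultraproduct $M$ has loose elements $I=\{e_1,\dots,e_m\}$. By Theorem \ref{thm:grid} it has an infinite grid minor $G$, such that a set of finite order is small exactly when it meets $E(G)$ in a finite set. We use this description of smallness also in extensions and minors. For a minor $N$ containing $e_i$, let $N^i$ be the corresponding minor of $M^{e_i}$.

\begin{claim}
Some minor $N$ is a platform $(P,Q)$ with $I\subseteq P$ and $\kappa(I,Q)=m$, such that $\kappa(\{e_i,e_i'\},Q)=2$ in $N^i$ for every $i$.
\end{claim}

\begin{proof}
The set $I$ has tangle rank $m$. Since $M$ is $3$-connected, $\{e_i,e_i'\}$ has tangle rank $2$ in $M^i$. Call the removal of an element outside $I$ \emph{legal} if it preserves these $m+1$ ranks. An element with an illegal removal lies in one of the $m+1$ tangle closures, and stays there under later legal removals. The union of these closures is always a small set of order at most $3m$.

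Remove elements as prescribed by $G$ for as long as this can be done legally, obtaining $N_1$. Then $E(N_1)-E(G)$ has finite order. So, in a fixed representation, the cycle vectors of $G$ that are dependencies of $N_1$ form a subspace of finite codimension. The same holds for the cut vectors of $G$ that lie in the row space of $N_1$.

Take a large finite square of $G$. Colour each $(r,s)$ by the coset of the cut of the vertex set $[1,r]\times[1,s]$. A monochromatic product set gives a large array of rectangular blocks whose cuts lie in the row space of $N_1$. Contract a spanning tree of each block. Apply the same argument to the boundaries of rectangles of faces in the resulting grid. We obtain a large grid minor $H$ all of whose cycles are dependencies, and all of whose vertex cuts lie in the row space. Keep disjoint upward paths from the top row of $H$ to the outside of the square, and delete the other unused edges at vertices of the square. If all these removals are made in $N_1$, then we have a platform with $Q=E(H)$.

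The graphs before and after the removals are $2$-connected. So the removals can be ordered to keep the graph $2$-connected throughout, by keeping a fundamental graph connected. Attempt this in $3m+1$ squares that avoid $I$ and are infinitely far apart, abandoning a square at its first illegal removal. By (G), the tangle closures cannot meet all these squares, so one attempt succeeds. As $H$ is large and is joined to the rest of $G$ by many disjoint paths, no set of order less than $m$ containing $Q$ is small. The claim follows.
\end{proof}

A \emph{gadget} is a set $Z_i\subseteq P$ that equals $\{e_i\}$, or equals $\{e_i,c_i\}$ where $c_i$ is a second point of the line $e_ie_i'$. By (L), if a partition of $E(N)$ splits a gadget, then one of its two elements can be moved across without increasing the order. Among the minors that are platforms with the same grid, choose a minimal one $N$ that has disjoint gadgets $Z_i$, for some of the indices $i$, such that:
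\begin{itemize}
\item[(a)] some $m$-element set $J\subseteq\bigcup Z_i$ meets every gadget and has $\kappa(J,Q)=m$;
\item[(b)] if $Z_i\subseteq Y\subseteq P$ and $Y$ splits no gadget, then $Y+e_i'$ has order at least $2$ in $N^i$.
\end{itemize}
By (a) there are at least $m/2$ gadgets.

\begin{claim}
$P$ is the union of the gadgets.
\end{claim}

\begin{proof}
Suppose $x\in P$ lies in no gadget. Some removal of $x$ preserves (a) and $N|Q$, so it violates (b). Hence there are $i$ and $Y$, with $Z_i+x\subseteq Y\subseteq P$, such that $Y$ splits no gadget and $Y+e_i'$ has order $2$. Choose them with $Y$ maximal. By (a), $Y$ contains at most two gadgets. If one of them has two elements, we may take it to be $Z_i$. Then (b), with the remark on split gadgets, gives $\kappa(\{e_i,e_i'\},E(N)-Y)=2$ in $N^i$.

By Tutte's Linking Theorem, we can contract a subset of $Y-e_i$ that is skew to $E(N)-Y$, so that $e_i,e_i'$ remain independent and span the rest of $Y$. Delete this rest, except for one further point of the line if there is one. This replaces $Y$ by a new gadget $Z_i$ of the same order. Discard the other gadget in $Y$, if any.

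Sets that do not split the new gadget have the same orders as before. So $J-Y$ is still independent for $\kappa(\cdot,Q)$, and extends within $Z_i$ to a set as in (a). Condition (b) persists for $Z_i$. It persists for every two-element gadget, since there it is a condition on $N$ alone. If $Z_j=\{e_j\}$ lies outside $Y$, then $E(N)-Y-e_j$ spans $e_j$, by the maximality of $Y$. So it spans $e_j'$, the replacement retains the order of $Y$ in $N^j$, and (b) persists for $Z_j$. This contradicts minimality.
\end{proof}

Choose a basis $C$ of $N/Q$, disjoint from $J$, with $C\cup J$ independent. By (L) we may exchange elements within gadgets so that $C$ contains no $c_i$, and $C\cup J$ contains the element $e_i$ of every gadget. Each gadget gives an ordered pair of representations of $N/C$. By Lemma \ref{lem:platform} there are at most $c_0^2$ such pairs. We count three kinds of gadgets.

First suppose $e_i\in C$, so that $c_i\in J$. Since $Z_i$ has order $2$, the cocircuit complementary to $\cl(Q\cup C-e_i)$ meets another gadget. By (L) it contains some $f\in J-c_i$. View $N/C$ as the projection onto the span of $Q$ along $C$. Replacing $e_i$ by $e_i'$ changes each projected vector by a multiple of the projection of $c_i$, and it moves $f$ to a different point. Since $J$ is independent in $N/C$, the pair of representations determines $i$. Thus $|C|\le c_0^2$.

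Next suppose $e_i\in J$ and $C+e_i$ does not span $e_i'$. Then the two representations of $N/C$ differ exactly at $e_i$. So there are at most $c_0^2$ such gadgets.

For each remaining gadget, the expansion of $e_i'$ in $C+e_i$ uses some $e_j\in C$. Fix $j$. By (L), $C'=C-e_j+e_i$ is a basis of $N/Q$ for any one such $i$. For every other such index $k$, the set $C'+e_k$ does not span $e_k'$, because $C\cup J$ is independent. Applying Lemma \ref{lem:platform} to $N/C'$, we see that each $j$ accounts for at most $c_0^2+1$ gadgets. So $m$ is bounded in terms of $c_0$, a contradiction.
\end{proof}

\section{Counting representations}\label{sec:count}

We show that a counterexample to Theorem \ref{thm:count} has minors with more and more independent loose or coloose elements.

Let $V\subseteq\F^E$ be the row space of a representation. Its \emph{trace} on $X$ is the pair of subspaces $V\cap\F^X\subseteq V|X$, up to scaling of coordinates. Their dimensions differ by $\lambda(X)$. Given a set $R$ of inequivalent representations, the \emph{variation} $\var(X)$ is the number of their traces on $X$. It is monotone in $X$, and $\var(E)=|R|$. Part (3) of the next lemma is essentially from \cite{GWbw}.

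\begin{lemma}\label{lem:var}
For each $k$ there is a $c$ such that the following hold for sets $X,Y$ of order at most $k$.
\begin{enumerate}
\item $\var(X\cup Y)\le c\var(X)\var(Y)$.
\item In any minor $N$, the variation of $X\cap E(N)$ is at most $c\var(X)$.
\item The representations fall into at most $c$ types such that, for any two of the same type, some representation has the trace of the first on $X$ and the trace of the second on $E-X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace on $X\cup Y$ is sandwiched between the direct sums of the traces on $X$ and $Y-X$, and these sums differ by a bounded dimension. This gives (1). Removing elements outside $X$ replaces the trace by a pair sandwiched within it, and the effect of removing elements of $X$ is determined by the trace. This gives (2).

For (3), call two subsets of $X$ \emph{alike} if they have the same local connectivity with every subset of $E-X$. In each representation, identify the intersection of the spans of $X$ and $E-X$ with $\F^{\lambda(X)}$. Subsets of $X$ whose spans cut out the same subspace of it are alike, so there are boundedly many classes. The type records which subspaces are cut out by each class. Gluing the two sides of representations of equal type along $\F^{\lambda(X)}$ gives all local connectivities, and hence all ranks, their correct values.
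\end{proof}

Let $(P,Q)$ partition $E(M)$, and let $X_0\subseteq P$. A minor $N$ with $Q\cup X_0\subseteq E(N)$ is \emph{tight} if it retains the orders of $Q$ and $X_0$, and every $Y\subseteq P\cap E(N)$ satisfies
\[
\lambda_N(Y)\ge\min\{|Y|,2\},\qquad\text{and}\qquad \lambda_N(Y)>\lambda(X_0)\ \text{ if }Y\supsetneq X_0 .
\]
If $M$ is tight, then Tutte's Linking Theorem gives a tight minor with exactly $\lambda(Q)-\lambda(X_0)$ elements outside $Q\cup X_0$. We call it a \emph{reduction} of $P$. The next lemma is a variant of the Splitter Theorem, which we will use much as it is used for stabilizers \cite{Whittle}.

\begin{lemma}\label{lem:splitter}
Let $M$ be representable and tight, and let $N$ be a proper tight minor. There are a tight minor $N'$ and an element $y\in P-X_0$ such that $N'\del y$ is a series extension, or $N'/y$ is a parallel extension, of a copy of $N$. The copy relabels only elements of $P-X_0$, and each representation of $M$ induces the same representation on $N$ and on the copy.
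\end{lemma}

\begin{proof}
Write $N=M_B[S_0]$. Choose $S\supseteq S_0$ maximal such that $M_B[S]$ arises from $N$ by $2$-sums with connected matroids, each replacing an element $s\in S_0\cap P-X_0$ by a set $Y_s\ni s$. Since $M$ is tight, $S\ne E$. So $S-X_0$ has order greater than $\lambda(X_0)$ in $M$. By \eqref{eq:cutrank}, there is a $y\notin S$ such that $X_0+y$ has order greater than $\lambda(X_0)$ in $M_B[S+y]$. By duality assume $y\notin B$. By the maximality of $S$, no $Y_s+y$ has order $1$ there.

Starting from $M_B[S+y]$, remove elements from the sets $Y_s$ for as long as possible, keeping their orders and keeping their summands connected when $y$ is deleted. Call the result $N'$. If $|Y_s|\ge2$, each of its elements has a removal that keeps the summand connected. Such a deletion does not change the order of $Y_s$. Such a contraction does so only if the element is spanned by the complement of $Y_s$. Thus $Y_s$ has rank at most $2$ and no deletable element. So it is a series pair of $N'\del y$, and it has order $2$ in $N'$.

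It remains to check tightness. A subset of $P$ of order at most $1$ in $N'$ lies in some $Y_s+y$, since $N$ is tight. It has at most one element, because $Y_s+y$ has order $2$ and $N'\del y$ has no coloop in $Y_s$. A proper superset of $X_0$ within $P$, of order at most $\lambda(X_0)$, could only be $X_0+y$, and this was excluded.
\end{proof}

For the rest of this section we work with internal matroids. For finite $\theta,j$, a \emph{$(\theta,j)$-stage} consists of a $3$-connected matroid, an infinite internal set $R$ of inequivalent representations, and a set $I$ of $j$ loose or coloose elements, such that:
\begin{itemize}
\item every partition of order less than $\theta$ has a side of finite variation;
\item $I$ is independent in the tangle formed by these sides.
\end{itemize}
These sides do form a tangle, by Lemma \ref{lem:var}(1).

\begin{lemma}\label{lem:round}
If $\theta\ge8j+16$ and there is a $(\theta,j)$-stage, then there is a $(\lfloor\theta/4\rfloor,j+1)$-stage.
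\end{lemma}

\begin{proof}
Let $(M,R,I)$ be the stage, and let $X_0$ be the tangle closure of $I$. Add to $R$ the pairs witnessing that the elements of $I$ are loose or coloose. Call a minor containing $X_0$ \emph{good} if it is $3$-connected, the members of $R$ are inequivalent on it, every partition of order less than $\theta-j-1$ has a side of finite variation, and $X_0$ is closed of order $j$.

\begin{claim}\label{cl:expose}
Let $M_1$ be good, and let $(P,Q)$ be a partition of order $k<\theta+j$, with $X_0\subseteq P$ and $\var(Q)$ infinite. Suppose that $\lambda(P\cup Y)\ge k$ for every $Y$ of finite order and finite variation. If two inequivalent representations of $M_1$ are equivalent on a reduction $N_0$ of $P$, then the lemma holds.
\end{claim}

\begin{proof}
The matroid $M_1$ is tight. Let $N$ be a tight minor. By \eqref{eq:split}, each partition of $N$ of order less than $\theta/4$ cuts $Q$ into two sets, one of which has order less than $\theta-j-1$ in $N$, and hence in $M_1$. So the partition has a side $Y$ with $\var(Y\cap Q)$ finite. Call this side small. Then $\lambda_N(P\cup Y)\ge k$, so submodularity gives
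\begin{equation}\label{eq:linked}
\lambda_N(Y\cap P)\le\lambda_N(Y).
\end{equation}

We first make $N_0$ $3$-connected. By \eqref{eq:linked} it is connected, and a small set of order $1$ with at least two elements contains exactly one element $p$ of $P$. This $p$ lies in the closure or coclosure of $Q$. There are finitely many such $p$, since $P$ contains no series or parallel pair. So there are finitely many maximal small sets of this kind. Move them into $P$, and in $N_0$ replace each by its element $p$. The hypotheses still hold, and now $N_0$ is $3$-connected.

By Lemma \ref{lem:var}(3), there is an infinite internal set of representations of $M_1$ with a common trace on $P$ and with distinct traces on $Q$ taken from $R$. Form $R'$ by adding the witnesses for $I$ and the two representations in the claim. Choose a largest tight minor $N$ on which two members of $R'$ are equivalent, and in which no small set of order at most $1$ has two elements of $Q$. Apply Lemma \ref{lem:splitter}. The members of $R'$ are inequivalent on $N'$, so $y$ and the elements of $I$ are loose or coloose there. Tightness gives $\kappa(I+y,Q)=j+1$, and then \eqref{eq:linked} shows that $I+y$ is independent in the tangle. The small side of any $2$-separation of $N'$ is a series or parallel pair with one element in $Q$. Removing these elements of $Q$ gives the required stage.
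\end{proof}

Choose a finite $F$ that bounds the variation of the small sets of $M$, and is large compared with $\theta$ and $\var(X_0)$. Among the good minors in which every partition of order less than $\theta$ has a side of variation at most $F$, let $M_0$ be minimal. These conditions are internal, so $M_0$ exists. Choose $e\in E(M_0)-X_0$, and let $X_1$ be the tangle closure of $X_0+e$. We find a proper good minor $M_1$ of $M_0$, or finish.

Suppose $X_1=X_0+e$. Then $X_0$ remains closed, of order $j$, after either removal of $e$. Let $M_1$ be the $3$-connected minor given by Bixby's Lemma. The series or parallel pairs involved avoid $X_0$. If two members of $R$ are equivalent on $M_1$, then $e$ is loose or coloose in $M_0$, and $(M_0,R,I+e)$ is the required stage. Otherwise $M_1$ is good.

Suppose instead that $|X_1-X_0|\ge2$, and let $M_1$ be a reduction of $X_1$. Consider a small set of $M_1$ that either has order at most $1$ and meets $X_1$, or has order at most $j$ and contains $X_0$. By submodularity, adding it to $X_1$ does not increase the order, so it lies within $X_1$. Tightness now shows that $M_1$ is $3$-connected and that $X_0$ is closed in it. If two members of $R$ are equivalent on $M_1$, apply Claim \ref{cl:expose} to $M_0$ with $P=X_1$. Otherwise $M_1$ is good.

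By the minimality of $M_0$, some partition of $M_1$ of order less than $\theta$ has variation greater than $F$ on both sides. One side has infinite variation. Choose $P$ of least order such that it contains $X_0$ and the other side, and its complement $Q$ has infinite variation. Then $\lambda(P)<\theta+j$ and $\var(P)>F$. By Lemma \ref{lem:var}(3), there are at least $F/c$ representations with a common trace on $Q$ and distinct traces on $P$ taken from $R$, where $c$ depends only on $\theta$. By Lemma \ref{lem:var}(1), the number of representations they induce on a reduction of $P$ is bounded in terms of $\theta$ and $\var(X_0)$. So two of them become equivalent, and Claim \ref{cl:expose} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
An ultraproduct $M$ of counterexamples has infinitely many inequivalent representations. For each finite $k$ it has no infinite chain of sets of order at most $k$. Given $\theta$, we can therefore choose a minimal set $Q$ of order less than $2\theta$ on which there are infinitely many traces. By Lemma \ref{lem:var}(3), there is an infinite set $R$ of inequivalent representations with a common trace on $E-Q$. If $\lambda(Y)<\theta$, then by \eqref{eq:split} one of $Q\cap Y$ and $Q-Y$ has order less than $2\theta$. By minimality it equals $Q$ or has finite variation. Either way, $Y$ or its complement has finite variation.

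So there is a $(\theta,0)$-stage for every $\theta$. By Lemma \ref{lem:round} there is a $(\theta,j)$-stage for all $\theta$ and $j$ with $\theta$ large compared with $j$. Take $j=2m$, and dualize if necessary so that $m$ of the elements are loose. This contradicts Theorem \ref{thm:loose}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In view of Theorem \ref{thm:bw}, it remains to prove the following.

\begin{theorem}
The excluded minors for $\F$-representability have bounded branch width.
\end{theorem}

We choose well-separated edges of a grid minor of an excluded minor $M$, and a representation of $M\del e$ for each chosen edge $e$. Theorem \ref{thm:count} forces most of these representations to agree, so that they come from a single matrix. The matroid of that matrix differs from $M$ only on sets containing a whole grid of chosen edges. This contradicts Theorem \ref{thm:relax}.

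\begin{proof}
Suppose not, and let $M$ be an ultraproduct of excluded minors whose branch widths tend to infinity. Then $M$ is $3$-connected. By Theorem \ref{thm:grid}, applied to a single-element deletion, it has an infinite grid minor $G$. Let $T_0$ be an infinite square array of horizontal edges of $G$, infinitely far from each other and from the boundary. In any minor obtained by removing finitely many elements of $T_0$, call a set of finite order \emph{small} if it meets $E(G)$ in a finite set. By (G),
\begin{equation}\label{eq:sparse}
|Y\cap T_0|\le\lambda(Y)\quad\text{for every small set }Y.
\end{equation}

Call an internal subset of $T_0$ \emph{thick} if it contains arbitrarily large finite square subarrays, whose rows and columns need not be consecutive. A thick set contains the edge sets of arbitrarily large grid minors of $G$, since each connecting path of a grid can be routed through one edge of the subarray. If a thick set is partitioned into finitely many internal sets, one of them is thick. So there is an ultrafilter on $T_0$ whose internal members are all thick. ``Almost all tuples'' refers to its iterated tensor powers.

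Every subtuple of almost every tuple has any given property of almost all tuples of that length. We also use the following observation. Suppose that each tuple $T$ of some length is assigned a set with boundedly many elements in $T_0$. Then, in almost every longer tuple, no term outside a given subtuple $T$ lies in the set assigned to $T$. Otherwise we could insert many terms in the same place, and all would lie in that set.

\begin{claim}\label{cl:type}
Up to duality, there is a function $s$ such that, for all $k,t$ and almost all $t$-tuples $T$, every small set of order at most $k$ in $M\del T$ has order at most $s(k)$ in $M$.
\end{claim}

\begin{proof}
Otherwise, for some $k$, no bound works for deletion and none works for contraction. Since $T$ is coindependent,
\[
\lambda_M(Y)-\lambda_{M\del T}(Y)=r(E-Y)-r(E-Y-T).
\]
So almost every tuple $T$ of some length has a small set $Y$ with $\lambda_{M\del T}(Y)\le k$, and a subtuple $J$ of length $2k+1$, in fixed places, that is independent in $M/(E-Y-T)$. Dually we get $T'$, $Y'$, and $J'$. Take $T$ and $T'$ to be subtuples of one longer tuple, meeting exactly in $J=J'$. By the observation, $Y$ and $Y'$ avoid $T\cup T'$.

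Let $N=M\del(T-J)/(T'-J)$. In $N$, the set $J$ is independent over $Y'-Y$ and is spanned by $Y'$. So the local connectivity between $Y\cap Y'$ and $(Y'-Y)\cup J$ is at least $|J|$, and $\lambda_N(Y\cap Y')\ge|J|$. By \eqref{eq:sparse}, $\lambda_N(Y\cup Y'\cup J)\ge|J|$. Now \eqref{eq:BC} gives $2k\ge|J|$, a contradiction.
\end{proof}

The remaining argument dualizes, so we assume the claim holds as stated.

\begin{claim}
For almost all $T$, the matroid $M\del T$ is connected.
\end{claim}

\begin{proof}
Otherwise almost every $T$ of some length has a nonempty small set $Y_T$ of order $0$ in $M\del T$. As $M$ is connected, some element of $T$ is not spanned by $E-Y_T-T$. Take $s(0)+1$ disjoint subtuples $T$ of one long tuple. The union of the sets $Y_T$ has order $0$ once the long tuple is deleted. Its order in $M$ is at least $s(0)+1$, contradicting Claim \ref{cl:type}.
\end{proof}

The \emph{core} of $M\del T$ is the part of its $2$-sum decomposition that lies on the large side of each displayed $2$-separation. By Theorem \ref{thm:nested} and Claim \ref{cl:type}, chains of sets of order at most $k$ in $M\del T$ have length bounded in terms of $k$ alone. So the core is $3$-connected. By Theorem \ref{thm:count} there is a $c$, independent of the length of $T$, such that for almost all $T$ the core has at most $c$ inequivalent representations.

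Each cross ratio $\chi$ of a connected matroid \emph{belongs} to one part, the one in which its four elements lie in different branches. Its value depends only on the representation of that part. It belongs to the core exactly when no small set of order at most $1$ contains two of its elements.

\begin{claim}\label{cl:witness}
Let $S\subseteq T\subseteq T_0$ be finite with $M\del T$ connected. Let $\chi$ be a cross ratio of $M\del T$ that belongs to the core of $M\del S$. Then $\chi$ belongs to the core of $M\del(T-J)$ for some $J\subseteq T-S$ with $|J|\le2$.
\end{claim}

\begin{proof}
Choose $J$ minimal. For each $g\in J$, the matroid $M\del(T-J)$ has a small set of order at most $2$ that contains $g$ and three elements of $\chi$. Any two of these sets share two elements of $\chi$, and small sets containing two such elements have order at least $2$. By submodularity their union has order at most $2$. Apply \eqref{eq:sparse}.
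\end{proof}

Choose, internally, a representation $A_e$ of $M\del e$ for each $e\in T_0$.

\begin{claim}\label{cl:agree}
For almost all $(e,f)$, the representations $A_e$ and $A_f$ are equivalent on the core of $M\del\{e,f\}$.
\end{claim}

\begin{proof}
Otherwise take a long tuple $T$ in which every pair fails. Given $e,f\in T$, change $A_f$ to agree with $A_e$ on all parts of $M\del\{e,f\}$ other than the core. Since $M\del T$ is connected and spanning, the two representations remain inequivalent on $M\del(T-y)$ for some $y\in T-\{e,f\}$. They differ on a cross ratio there, and it must belong to the core of $M\del\{e,f\}$. So, by Claim \ref{cl:witness}, there is a set $J_{ef}\subseteq T-\{e,f\}$ of size at most $3$ such that $A_e$ and $A_f$ differ on the core of $M\del S$ whenever $\{e,f\}\subseteq S\subseteq T-J_{ef}$.

If $T$ is long enough, a random $(c+1)$-subset $S$ avoids $J_{ef}$ for all $e,f\in S$ with positive probability. The core of $M\del S$ then has $c+1$ inequivalent representations, a contradiction.
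\end{proof}

We can now fix $e_1,\dots,e_{10}$ and a thick set $W$ with the following property. For each $w\in W$, writing $T=\{e_1,\dots,e_{10},w\}$, the matroid $M\del T$ is connected and every pair in $T$ satisfies the conclusion of Claim \ref{cl:agree}.

\begin{claim}
There is a matrix $A$ with $M[A]\del w=M\del w$ for all $w\in W$.
\end{claim}

\begin{proof}
Fix $w$, and let $\mathcal X$ be the set of cross ratios of the matroids $M\del(T-y)$ with $y\in T$. Let $\chi\in\mathcal X$. As $M$ is $3$-connected, Claim \ref{cl:witness} gives a set $J_\chi\subseteq T$ of size at most $3$ such that $\chi$ belongs to the core of $M\del S$ for all $S\subseteq T-J_\chi$. So all $A_f$ with $f\in T-J_\chi$ give $\chi$ the same value, which we call \emph{correct}. If $e\in T$ and $\chi$ belongs to the core of $M\del e$, then it belongs to the core of $M\del\{e,f\}$ for some $f\notin J_\chi$, again by Claim \ref{cl:witness}. So $A_e$ gives it the correct value.

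Now let $\Pi$ be a nonbinary part of $M\del e$ other than the core. It lies within a small set $Y$ of order $1$, and $|Y\cap T|\le1$. Deleting elements of $T-Y$ leaves $\Pi$ as a part. So each $A_f$ with $f\in T-Y$ induces a representation of $\Pi$, and some $\chi_0\in\mathcal X$ belongs to $\Pi$.

Let $f,f'\in T-Y-J_{\chi_0}-e$, and let $\chi$ be a cross ratio of $M\del\{e,f,f'\}$ belonging to $\Pi$. A set of order at most $1$ in $M\del\{f,f'\}$ that contains two elements of $\chi$ contains all but one branch of $\Pi$, and so contains two elements of $\chi_0$. Such a set is not small. Hence $\chi$ belongs to the core of $M\del\{f,f'\}$. It follows that all these $A_f$ induce the same representation of $\Pi$. It gives the correct value to each $\chi\in\mathcal X$ belonging to $\Pi$, since we may choose $f\notin J_\chi$.

Let $A_e^*$ arise from $A_e$ by substituting this representation on every such part $\Pi$. Then $A_e^*$ gives the correct value to all cross ratios of $M\del e$ in $\mathcal X$. So $A_e^*$ and $A_f^*$ are equivalent on $M\del(T-y)$ for all $y\ne e,f$. Normalize all the $A_e^*$ to be equal on $M\del T$. As this matroid is connected and spanning, each $y\in T$ has the same position in all $A_e^*$ with $e\ne y$. This gives a matrix $A$ extending every $A_e^*$.

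It remains to see that $A$ does not depend on $w$. The representation substituted on a part of $M\del e_1$ is induced by a majority of $A_{e_2},\dots,A_{e_{10}}$. So $A_{e_1}^*$ does not depend on $w$, and neither does $A_{e_2}^*$. These two determine $A$ up to equivalence, because $M\del\{e_1,e_2\}$ is connected.
\end{proof}

Since $M$ is not representable, the rank functions of $M$ and $M[A]$ differ on some set, and every such set contains $W$. Take a large finite grid minor $H$ of $M$ with $E(H)\subseteq W$, and an edge $a$ of $H$. The matroids $M/a$ and $M[A]/a$ are both representable. The family $\mathcal S$ of sets on which their ranks differ is nonempty, and each member contains $E(H)-a$.

While $\mathcal S$ has two members, choose an element that lies in just one of them. It is not in $E(H)$. Remove it from both matroids in the way that keeps $H/a$ as a minor of the first. Its rank is the same in both matroids. So the new family consists of the members that avoid it, or of the members that contain it with that element omitted. The new family is therefore nonempty, and its members still contain $E(H)-a$.

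This internal process ends with two representable matroids whose rank functions differ on exactly one set. One of them has $H/a$ as a minor. For $H$ large enough, this contradicts Theorem \ref{thm:relax}.
\end{proof}

\section{Applications}\label{sec:app}

An excluded minor for an intersection of minor-closed classes is an excluded minor for one of them. So Theorem \ref{thm:main} has the following consequence.

\begin{corollary}
For any finite set of finite fields, the class of matroids representable over all of them has finitely many excluded minors. In particular this holds for the dyadic matroids and for the golden-mean matroids.
\end{corollary}

Geelen and Hoersch \cite{GH} show that a bound on branch width for representable circuit-hyperplane relaxations, over all finite fields, implies one for representable fragile matroids. So Theorem \ref{thm:relax} also gives the Bounded Canopy Conjecture, which was the hypothesis in \cite{MWZ}.

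\begin{corollary}
For every finite field $\F$ and every matroid $N$, the $\F$-representable $N$-fragile matroids that have an $N$-minor have bounded branch width.
\end{corollary}

We do not prove the extension of Rota's Conjecture to all finitary partial fields that is proposed in \cite{MWZ}, nor that the $\F$-representable matroids are well-quasi-ordered.

\end{document}
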